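\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\A}{\mathscr{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\codim}{codim}

\title[A criterion for convergence towards Green currents]{A necessary and sufficient condition for convergence towards the Green currents of every bidegree on $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\P^k$ of degree $d\ge2$, with Green current $T$. For every $1\le p\le k$, we determine exactly which positive closed $(p,p)$-currents $S$ of mass $1$ satisfy $d^{-pn}(f^n)^*S\to T^p$. The current must have no mass on the exceptional set, and no excess of intersection with the finitely many periodic subvarieties that attract nearby points at the maximal rate. As an application, we characterize the maps for which $T^p$ is the only totally invariant positive closed $(p,p)$-current of mass $1$.
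\end{abstract}

\keywords{Endomorphisms of projective spaces, Green currents, equidistribution, exceptional sets}
\maketitle

\noindent\textbf{AMS classification:} 37F80, 32H50, 32U40

\section{Introduction}

A basic problem in complex dynamics is to describe the distribution of the preimages of points, of subvarieties and, more generally, of positive closed currents. See \cite{Brolin,FLM,Lyubich} for its solution in dimension one and \cite{DS10} for an account of the theory in higher dimension. Let $f$ be a holomorphic endomorphism of $\P^k$ of algebraic degree $d\ge2$, and let $\omega$ be the Fubini--Study form of mass $1$. The forms $d^{-n}(f^n)^*\omega$ converge to the \emph{Green current} $T$. This current has continuous potentials, and its powers satisfy $f^*T^p=d^pT^p$. The \emph{equidistribution problem} in bidegree $(p,p)$ asks for which positive closed $(p,p)$-currents $S$ of mass $1$ one has
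\begin{equation}\label{eq:conv}
d^{-pn}(f^n)^*S\longrightarrow T^p .
\end{equation}

For $p=k$, the answer is due to Dinh and Sibony \cite{DS03}, after work of Forn\ae ss--Sibony \cite{FS} and Briend--Duval \cite{BD}. There is a largest proper algebraic set $\E$ with $f^{-1}(\E)=\E$, called the \emph{exceptional set}, and \eqref{eq:conv} holds if and only if the measure $S$ does not charge $\E$. For $p=1$ and $k=2$, Favre and Jonsson \cite{FJ} characterized \eqref{eq:conv} by the vanishing of finitely many Lelong numbers. For $p=1$ and $k\geq3$, sufficient conditions are given in \cite{Guedj,DS08,Taflin,Parra}.

Less is known for $1<p<k$. The convergence holds for linear subspaces outside a pluripolar family \cite{RS}, for all currents when $f$ is Zariski generic \cite{DS09}, and for currents which are smooth near a certain invariant algebraic set \cite{Ahn16}. Related results on K\"ahler manifolds are in \cite{Ahn24,AV,LV}. To our knowledge, no necessary and sufficient condition has been obtained in these bidegrees.

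\subsection{Main results}
Our criterion involves two notions. The first singles out some subvarieties. For an irreducible algebraic set $Y\subsetneq\P^k$, let $o_n(Y)$ be the smallest order of vanishing along $Y$ of $h\circ f^n$, where $h$ is a homogeneous polynomial vanishing on $f^n(Y)$. We say that $Y$ is \emph{maximally attracting} if it is periodic and
\[
\inf_{n\ge1}\ d^{-n}o_n(Y)>0 .
\]
These subvarieties form a finite family $\A$, and they are contained in $\E$, see Lemma~\ref{lem:finite}.

The second notion measures the failure of a current to meet a subvariety properly. Given an algebraic set $Z\subsetneq \P^k$, choose homogeneous polynomials $h_a$ of a common degree $t$ which generate its ideal sheaf, and put
\[
u_Z:=\frac1{2t}\log\frac{\sum_a|h_a(z)|^2}{|z|^{2t}} .
\]
Let $S$ be a positive closed current of bidimension $(q,q)$ and mass $\|S\|$. Its \emph{excess along $Z$} is the non-negative number
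\begin{equation}\label{eq:defex}
\ex(S,Z):=\|S\|-\int_{\P^k\setminus Z}S\wedge\omega^{q-j}\wedge(\omega+dd^cu_Z)^j,
\qquad j:=\min(q,\codim Z-1).
\end{equation}
This is a generalized Lelong number, in the spirit of \cite{Demailly,DS18}. Its vanishing does not depend on the choice of the $h_a$. If $S$ is a measure, the excess is $S(Z)$. If $Z$ is a point or if $S$ has bidegree $(1,1)$, it is a positive multiple of the generic Lelong number of $S$ along the irreducible set $Z$.

\begin{theorem}\label{thm:main}
Let $f$ be a holomorphic endomorphism of $\P^k$ of degree $d\ge2$. Let $S$ be a positive closed $(p,p)$-current of mass $1$, with $1\le p\le k$. Then $d^{-pn}(f^n)^*S$ converges to $T^p$ if and only if the following two conditions hold:
\begin{enumerate}
\item[(i)] $S$ has no mass on $\E$;
\item[(ii)] $\ex(S,E)=0$ for every $E\in\A$.
\end{enumerate}
\end{theorem}

No genericity is required of $f$, and no regularity or integrability is required of $S$. The first application is a characterization of uniqueness. We set $\dim\varnothing=-1$.

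\begin{corollary}\label{cor:unique}
For $1\le p\le k$, the following are equivalent:
\begin{enumerate}
\item[(a)] \eqref{eq:conv} holds for every positive closed $(p,p)$-current $S$ of mass $1$;
\item[(b)] $T^p$ is the only such current with $f^*S=d^pS$;
\item[(c)] $\A$ is empty and $\dim\E<k-p$.
\end{enumerate}
\end{corollary}

The second application concerns an algebraic set $H$ of pure codimension $p$. We say that $H$ meets $E$ \emph{properly} if $H\cap E$ is empty or has dimension $\dim E-p$.

\begin{corollary}\label{cor:var}
The currents $d^{-pn}(f^n)^*[H]$ converge to $(\deg H)\,T^p$ if and only if no component of $H$ lies in $\E$ and $H$ meets every $E\in\A$ properly.
\end{corollary}

Dinh and Sibony \cite[Conjecture 1.4]{DS08} proposed, as a sufficient condition, that $H$ meet properly every component of every totally invariant algebraic set. Corollary~\ref{cor:var} contains that statement, and Section~\ref{s:examples} shows that their condition is not necessary. By a recent theorem of Luo and Meng \cite{LM}, the members of $\A$ are linear subspaces. We do not use this fact.

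\smallskip

Our method has points in common with the work of Bianchi, Boymurodov and Rakhimov \cite{BBR} on measures of large entropy for automorphisms. They measure a non-closed current by pairing a positive majorant with positive closed forms, so that its growth can be read in cohomology. They then run a recursion in which each step applies $dd^c$ to the previous localized test object. Their statements need invertibility and are not used here, but we borrow their use of localized non-closed currents in the proof of Lemma~\ref{lem:trunc}, with the set of degenerate derivatives in the role of the localizing set.

The distance from $d^{-pn}(f^n)^*S$ to $T^p$ is bounded by a linking energy between $S$ and $(f^n)_*\omega^{k-p+1}$. This energy concentrates where $Df^n$ is very degenerate. As in the volume estimates of \cite{FS,FJ,Guedj}, only the last iterates matter, and they localize the energy near an algebraic set $Z$. Applying $dd^c$ to $u_Z$ then replaces $S$ by a current of smaller dimension. After $k-p$ steps we reach a measure, so the problem reduces to the energy of a single point. A recurrence argument shows that this energy is negligible unless the point lies on a maximally attracting subvariety of dimension at most $p-1$.

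\smallskip

{\bf Outline of the paper.}
Section~\ref{s:prelim} fixes notation and collects integral estimates. In Section~\ref{s:energy} we define the linking energy and establish the recursion. Section~\ref{s:attr} studies the family $\A$ and proves that (i) and (ii) are necessary. The energy of a point is estimated in Section~\ref{s:decay}, and the main results are proved in Section~\ref{s:proof}. Sections~\ref{s:examples} and~\ref{s:final} contain an example and some questions.

\section{Preliminaries}\label{s:prelim}

\subsection{Currents and their pull-backs}
We write $X:=\P^k$ and normalize $dd^c$ so that $\omega=dd^c\log|z|$. As in \cite{DS09}, positivity is meant in the strong sense. The mass of a positive closed current is computed with $\omega$ and depends only on its cohomology class. For a $(1,1)$-form $\beta$ we write $\beta_u:=\beta+dd^cu$, and we call $u$ \emph{$\beta$-psh} if it is quasi-psh and $\beta_u\ge0$. Unless we say otherwise, the constants implicit in $\lesssim$ depend only on $f$.

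For a positive closed $(s,s)$-current $S$, put $LS:=d^{-s}f^*S$. The operator $L$ is well defined, preserves the mass and is weakly continuous \cite{DS07}. We have
\[
\omega_n:=L^n\omega=\omega+dd^cg_n,\qquad T=\omega+dd^cg,
\]
where the functions $g_n\le0$ are smooth and converge uniformly to $g$. It follows that $S\mapsto S\wedge T^i$ is continuous and that
\begin{equation}\label{eq:wedge}
L^n(S\wedge\omega^i)-L^nS\wedge T^i=L^nS\wedge(\omega_n^i-T^i)\longrightarrow0 .
\end{equation}
The measure $\mu:=T^k$ integrates all quasi-psh functions, so it does not charge proper algebraic sets. We will use the following result, see \cite{DS03,DS08,DS10}.

\begin{theorem}[Dinh--Sibony]\label{thm:DS}
There are finitely many algebraic sets $Z\subsetneq X$ with $f^{-1}(Z)=Z$. If $a$ does not belong to their union $\E$, then $L^n\delta_a\to\mu$.
\end{theorem}

For small $\rho>0$, fix a smooth probability density on the unitary group, supported in the ball of radius $\rho$ around the identity and bounded by $\rho^{-c_0}$, where $c_0$ depends only on $k$. For a current $S$, let $S_\rho$ be the average of the currents $\gamma_*S$ for this density. It is a smooth form, and $S_\rho\to S$ as $\rho\to0$. If $S$ is a positive closed $(p,p)$-current of mass $1$, then so is $S_\rho$. Moreover $S_\rho\le\rho^{-c_0}\omega^p$, because the Haar average of the $\gamma_*S$ is $\omega^p$.

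\subsection{Truncations and the excess}
We use the distance $\dist(x,y):=|x\wedge y|/(|x||y|)$, with $\dist(\cdot,\varnothing):=1$. We scale the polynomials $h_a$ so that $u_Z\le-1$, and we put $u_\varnothing:=-1$. The function $u_Z$ is $\omega$-psh. By \L ojasiewicz's inequality,
\begin{equation}\label{eq:loj}
-u_Z\asymp 1-\log\dist(\cdot,Z),
\end{equation}
with constants depending on $Z$.

Fix a smooth convex function $\psi$ with $\psi(s)=0$ for $s\le-1$ and $\psi(s)=s$ for $s\ge1$. For $u\le-1$ and $D\ge2$, set $u^D:=\psi(u+D)-D$. Then
\[
\max(u,-D)\le u^D\le\max(u,1-D),\qquad u^D=u\ \text{ on }\{u>1-D\}.
\]
The functions $u_Z^D$ are smooth and $\omega$-psh, and they decrease to $u_Z$ as $D\to\infty$.

Take $S$, $j$ as in \eqref{eq:defex} and $u=u_Z$. The measure $S\wedge\omega^{q-j}\wedge\omega_{u^D}^j$ has mass $\|S\|$ and agrees with $S\wedge\omega^{q-j}\wedge\omega_u^j$ on $\{u>1-D\}$. Its mass on $\{u\le1-D\}$ therefore decreases to $\ex(S,Z)$. Using dominated convergence on $X\setminus Z$, we get
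\begin{equation}\label{eq:exenergy}
(D-1)\ex(S,Z)\le\int-u^D\,S\wedge\omega^{q-j}\wedge\omega_{u^D}^j=D\ex(S,Z)+o(D).
\end{equation}

\subsection{Four integral estimates}
In the next two lemmas, $\beta$ is a smooth positive closed $(1,1)$-form of mass $1$.

\begin{lemma}\label{lem:stokes}
Let $\Gamma$ be a positive closed current of bidimension $(1,1)$, let $w$ be $\beta$-psh, and let $h$ be a difference of continuous quasi-psh functions. Assume that $w$ is smooth, or that $h$ and $\Gamma$ are smooth. Then $|\int w\,dd^ch\wedge\Gamma|\le2\|h\|_\infty\|\Gamma\|$.
\end{lemma}

\begin{proof}
The integral equals $\int h\,(\beta_w-\beta)\wedge\Gamma$.
\end{proof}

The next lemma is a standard use of the Cauchy--Schwarz inequality, compare \cite{BBGZ}.

\begin{lemma}\label{lem:CS}
Let $\Theta$ be a positive closed current of bidimension $(j,j)$ and mass $1$. Let $w,w_1,\dots,w_j$ be smooth $\beta$-psh functions with values in $[-D,0]$. Then
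\[
\frac1D\int-w\,\beta_{w_1}\wedge\dots\wedge\beta_{w_j}\wedge\Theta\le4\Big(\frac1D\int-w\,\beta_w^j\wedge\Theta\Big)^{2^{-j}}.
\]
\end{lemma}

\begin{proof}
Put $a_i:=D^{-1}\int-w\,\beta_w^{j-i}\wedge\beta_{w_1}\wedge\dots\wedge\beta_{w_i}\wedge\Theta\in[0,1]$. Let $\Gamma$ be the product of the factors common to $a_{i-1}$ and $a_i$. Then
\[
Da_{i-1}=\int-w\,\beta\wedge\Gamma+\int dw\wedge d^cw\wedge\Gamma,\qquad
Da_i=\int-w\,\beta\wedge\Gamma+\int dw\wedge d^cw_i\wedge\Gamma .
\]
Since $\int dw_i\wedge d^cw_i\wedge\Gamma\le D$, we obtain $a_i\le a_{i-1}+a_{i-1}^{1/2}\le2a_{i-1}^{1/2}$. Iterate this inequality.
\end{proof}

Together with \eqref{eq:loj} and \eqref{eq:exenergy}, this lemma shows that the vanishing of $\ex(S,Z)$ is independent of the choice of $u_Z$.

\begin{lemma}\label{lem:flag}
Let $Z_1,\dots,Z_j$ be algebraic sets with $\codim Z_i\ge i$, where $j\le k$, and put $u_i:=u_{Z_i}$. Then $\int-u_j^D\,\omega_{u_1^D}\wedge\dots\wedge\omega_{u_{j-1}^D}\wedge\omega^{k-j+1}$ is bounded independently of $D$.
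\end{lemma}

\begin{proof}
Any $m$ of the sets $Z_i$ intersect in codimension at least $m$. Under this condition, the current $u_j\,\omega_{u_1}\wedge\dots\wedge\omega_{u_{j-1}}$ has finite mass and is the limit of its decreasing approximations, by \cite[III.4.5 and III.4.9]{Demailly}.
\end{proof}

Set $\varphi(x,y):=\log\dist(x,y)-1$. For fixed $y$, the function $\varphi(\cdot,y)$ is $\omega$-psh, and the form $\omega^k_{\varphi(\cdot,y)}$ vanishes outside $y$.

\begin{lemma}\label{lem:point}
Let $W:=d^{-n}\varphi^D(f^n(\cdot),y)$. Let $\Gamma$ be a positive closed current of bidimension $(1,1)$ and let $h$ be smooth. Then
\[
\int-W\omega_n\wedge\Gamma\lesssim d^{-n}\|\Gamma\|\qquad\text{and}\qquad
\int-W\omega_h\wedge\Gamma\lesssim(1+\|h\|_\infty)\|\Gamma\| .
\]
\end{lemma}

\begin{proof}
The first integral is $d^{-2n}\int-\varphi^D(\cdot,y)\,\omega\wedge(f^n)_*\Gamma$. By Lelong's monotonicity, the measure $\omega\wedge(f^n)_*\Gamma$ gives mass $\lesssim\rho^2d^n\|\Gamma\|$ to balls of radius $\rho$. This proves the first bound. The second follows from Lemma~\ref{lem:stokes}, since $W$ is $\omega_n$-psh.
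\end{proof}

\section{The linking energy and its recursion}\label{s:energy}

In this section $1\le p\le k-1$ and $q:=k-p$.

\subsection{The linking energy}
On $X\times X$, put $\theta:=2\omega(x)+2\omega(y)$ and $F_n(x,y):=(f^n(x),y)$. The function $\varphi$ is $(\theta/2)$-psh. Uniformly in $D$, we have
\begin{equation}\label{eq:theta}
\theta/2\le\theta_{\varphi^D}\lesssim\dist(x,y)^{-2}\,\theta .
\end{equation}

\begin{definition}
Let $p\le r\le k$, and let $S$ be a positive closed current of bidimension $(r-p,r-p)$ and mass $1$. We set
\[
\sigma_n:=d^{-(p-1)n}F_n^*(\theta_{\varphi^D}^{r-1})\wedge\omega(x)^{q+1}\wedge S(y),
\qquad
I_n(S,D):=\int-\varphi^D\circ F_n\,d\sigma_n .
\]
\end{definition}

The positive measure $\sigma_n$ has mass $2^{r-1}\binom{r-1}{p-1}$. In particular $I_n(S,D)\ge1$. For $r=k$, the energy controls a potential of $L^nS$.

\begin{lemma}\label{lem:kernel}
Let $S\le e^D\omega^p$ be a smooth positive closed $(p,p)$-form of mass $1$. There is a smooth form $U_S$ with $dd^cU_S=S-\omega^p$ and $\|U_S\|_{L^1}\lesssim1$ such that, for every continuous real $(q+1,q+1)$-form $\Psi$,
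\[
d^{-(p-1)n}\Big|\int(f^n)^*U_S\wedge\Psi\Big|\lesssim\|\Psi\|_\infty\,I_n(S,D).
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the diagonal. We use the Green kernel of \cite{BGS}, see also \cite[Section~2.3]{DS09}. It is a real $(k-1,k-1)$-form $G$ with $dd^cG=[\Delta]-\sum_i\omega(x)^i\wedge\omega(y)^{k-i}$. On the blow-up of $\Delta$ it can be written $\varphi\eta+\eta'$, with $\eta$ and $\eta'$ smooth. Since $\theta_\varphi$ extends to a K\"ahler form on this blow-up, we have $\pm G\lesssim-\varphi\,\theta_\varphi^{k-1}$ outside $\Delta$.

Put $U_S(x):=\int_yG(x,y)\wedge S(y)$. The $L^1$ bound follows from \eqref{eq:theta}. It remains to bound the integral defining $I_n(S,D)$ when $\varphi^D$ is replaced by $\varphi$. The region where $\varphi\circ F_n>1-D$ contributes at most $I_n(S,D)$. On its complement we integrate first in $y$. By \eqref{eq:theta} and the bound on $S$, this region contributes $\lesssim e^D\cdot De^{-2D}\lesssim1$.
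\end{proof}

\subsection{Two estimates on the derivative}
Let $s_1\ge\dots\ge s_k$ denote the singular values of a linear map. Put $v:=\log|\mathrm{Jac}\,f|-c$, where $c$ is so large that $v\le0$ and $s_k(Df)\ge e^v$. Define
\[
J_n:=\sum_{i=0}^{n-1}v\circ f^i,\qquad\text{so that}\qquad s_k(Df^n)\ge e^{J_n}.
\]
The first estimate shows that the early iterates contribute little to the degeneracy of $Df^n$. It rests on the fact that $\omega^{q+1}-\omega_n^{q+1}$ has a non-closed potential whose pairing with any positive closed current is bounded in cohomology.

\begin{lemma}\label{lem:jac}
Let $V$ be a smooth positive closed $(p-1,p-1)$-form. For $0\le m\le n$,
\[
\int-J_m\,L^nV\wedge\omega^{q+1}\lesssim d^m\|V\|_{L^{1+1/k}} .
\]
\end{lemma}

\begin{proof}
Choose $a>0$ such that $v$ is $a\omega$-psh, and put $v_l:=d^{-kl}(f^l)_*v\le0$. The function $v-ag$ is $aT$-psh, and $d^{-kl}(f^l)_*T=d^{-l}T$. Hence $v_l$ differs from an $a\omega$-psh function by a uniformly bounded one. As $\int v_l\,d\mu=\int v\,d\mu$ is finite, the $v_l$ are bounded in $L^{k+1}$. For $i<m$, H\"older's inequality gives
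\[
\int-(v\circ f^i)\,L^nV\wedge\omega_n^{q+1}=\int-v_{n-i}\,V\wedge\omega^{q+1}\lesssim\|V\|_{L^{1+1/k}} .
\]
Now $\omega_n^{q+1}-\omega^{q+1}=dd^cg_n\wedge\sum_{j}\omega^j\wedge\omega_n^{q-j}$, and $v\circ f^i$ is $ad^i\omega_i$-psh. By Lemma~\ref{lem:stokes}, replacing $\omega_n^{q+1}$ by $\omega^{q+1}$ changes the integral by $\lesssim d^i\|V\|$. Sum over $i$.
\end{proof}

The second estimate shows that the energy is carried by the points where the $r$-th singular value is small. It is an analogue of the lemma on the logarithmic derivative in value distribution theory, compare \cite{CG}.

\begin{lemma}\label{lem:smt}
Let $S$ be a smooth positive closed form of bidimension $(r-p,r-p)$ and mass $1$. For $n\ge1$ and $D\ge2$,
\[
\int\big(-\varphi^D\circ F_n+2\log s_r(Df^n(x))\big)^+\,d\sigma_n\lesssim n .
\]
\end{lemma}

\begin{proof}
Let $h:=(\dist^2+e^{-2D})^{1/2}$, so that $h\asymp e^{\varphi^D}$. Since $\log h$ is $(\theta/2)$-psh and $h\le2$, the closed form $\alpha_0:=2\theta+dd^ch$ satisfies $\alpha_0\ge\theta$. Fix $y$ and take affine coordinates $z$ centered at $y$, in which $\dist^2=|z|^2/(1+|z|^2)$. A direct computation gives $dd^c_zh\ge(5h)^{-1}dd^c|z|^2$ for small $|z|$. Hence $\alpha_0\gtrsim h^{-1}\omega$ on every slice $X\times\{y\}$.

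Put $\alpha:=F_n^*(\theta_{\varphi^D}+\alpha_0)$. Let $P\subset T_yX$ be a subspace of dimension $r-p$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\alpha$ with respect to $\theta$ on the space $T_xX\times P$, which has dimension $r+q$. On some $r$-dimensional subspace of $T_xX$, the map $Df^n$ multiplies lengths by at least $s_r(Df^n)$. By the min-max principle,
\[
\lambda_r\gtrsim\Lambda:=e^{-\varphi^D\circ F_n}\,s_r(Df^n)^2 .
\]
On $T_xX\times P$, the forms $\alpha^r\wedge\theta^q$ and $\alpha^{r-1}\wedge\theta^{q+1}$ are comparable to $\lambda_1\cdots\lambda_r\,\theta^{r+q}$ and $\lambda_1\cdots\lambda_{r-1}\,\theta^{r+q}$, respectively. So $\Lambda\,\alpha^{r-1}\wedge\theta^{q+1}\lesssim\alpha^r\wedge\theta^q$ on this space. At each point, $S$ is a positive combination of forms dual to such subspaces $P$. Therefore
\[
\int\Lambda\,d\sigma_n\lesssim\int\alpha^r\wedge\theta^q\wedge S(y)\lesssim d^{kn},
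\]
where the last integral is computed in cohomology. Apply Jensen's inequality to $\log(1+\Lambda)$.
\end{proof}

\subsection{The recursion}

\begin{lemma}\label{lem:rec}
There is a constant $c$ with the following property. For $p\le r\le k$ and $M\ge1$, there are an algebraic set $Z$ with $\dim Z\le r-1$ and a constant $C_M$ such that
\[
I_n(S,D)\le c\,d^{n-M}+C_M\Big(n+\int-u_Z^D\,\omega^{r-p}\wedge S+I_n(S\wedge\omega_{u_Z^D},D)\Big)
\]
for all $n\ge M$, $D\ge2$ and $S$ as in Lemma~\ref{lem:smt}. The last term is omitted when $r=p$.
\end{lemma}

\begin{proof}
Let $Z$ be the image under $f^M$ of the algebraic set where $Df^M$ has rank less than $r$. The restriction of $f^M$ to any component of that set has rank less than $r$, so $\dim Z\le r-1$. Write $u:=u_Z$. The constant $C_M$ may increase from line to line.

\L ojasiewicz's inequality gives $\log s_r(Df^M)\ge C_M\,u\circ f^M$. Hence
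\[
\log s_r(Df^n)\ge J_{n-M}+C_M\,u\circ f^n .
\]
By \eqref{eq:loj} and the triangle inequality, $\min(-\varphi^D(x',y),-u(x'))\le-C_Mu^D(y)$ for all $x'$ and $y$. Let $\ell\ge0$ be the integrand in Lemma~\ref{lem:smt}. Since $\ell-2J_{n-M}\ge0$, we obtain
\[
-\varphi^D\circ F_n\le\ell-2J_{n-M}+\min\big(-\varphi^D\circ F_n,\,-C_Mu\circ f^n\big)\le\ell-2J_{n-M}(x)-C_Mu^D(y).
\]

We integrate this inequality against $\sigma_n$. The first term gives $\lesssim n$. The image of $\sigma_n$ on the first factor is $L^nV\wedge\omega^{q+1}$, where $V:=\int_y\theta_{\varphi^D}^{r-1}\wedge S(y)$. By \eqref{eq:theta}, the coefficients of $V$ are dominated by an average of the functions $\dist(\cdot,y)^{2-2k}$. Thus $\|V\|_{L^{1+1/k}}\lesssim1$, and Lemma~\ref{lem:jac} bounds the second term by $c\,d^{n-M}$.

For the third term, write $\theta_{\varphi^D}^{r-1}=\theta^{r-1}+dd^c\varphi^D\wedge\Omega$, where
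\[
0\le\Omega:=\sum_{i=0}^{r-2}\theta_{\varphi^D}^i\wedge\theta^{r-2-i}\lesssim\theta_{\varphi^D}^{r-2}.
\]
The form $\theta^{r-1}$ contributes a constant times $\int-u^D\omega^{r-p}\wedge S$. By Stokes' formula, the rest contributes
\[
d^{-(p-1)n}\int-(\varphi^D\circ F_n)\,F_n^*\Omega\wedge\omega(x)^{q+1}\wedge(dd^cu^D\wedge S)(y).
\]
This vanishes if $r=p$. Otherwise it is $\lesssim I_n(S\wedge\omega_{u^D},D)$, as $dd^cu^D\le\omega_{u^D}$.
\end{proof}

For a positive closed $(p,p)$-current $S$ of mass $1$, define
\[
b(S):=\sup\int-w_0\,\omega_{w_1}\wedge\dots\wedge\omega_{w_{q-1}}\wedge\omega\wedge(S-\omega^p)\in[0,\infty],
\]
where the $w_i$ range over the smooth $\omega$-psh functions. This quantity is convex in $S$ and invariant under the unitary group. Hence $b(S_\rho)\le b(S)$.

\begin{proposition}\label{prop:descent}
For every $\varepsilon>0$ there are constants $C$, $n_0$ and algebraic sets $Z_{p-1},\dots,Z_{k-1}$, with $\dim Z_i\le i$, such that the following holds. Let $S$ be a smooth positive closed $(p,p)$-form of mass $1$, and let $n\ge n_0$ and $D\ge2$. Put $u_i:=u_{Z_i}$ and $\nu:=S\wedge\omega_{u_p^D}\wedge\dots\wedge\omega_{u_{k-1}^D}$. Then
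\[
I_n(S,D)\le\varepsilon d^n+C\big(n+b(S)\big)+C\min\Big\{\int I_n(\delta_y,D)\,d\nu(y),\ \int-u_{p-1}^D\,d\nu\Big\}.
\]
\end{proposition}

\begin{proof}
Put $S_k:=S$. For $r=k,k-1,\dots,p$ in turn, apply Lemma~\ref{lem:rec} to $S_r$ with an integer $M_r$. Call $Z_{r-1}$ the resulting set and, if $r>p$, put $S_{r-1}:=S_r\wedge\omega_{u_{r-1}^D}$. We choose $M_r$ so that
\[
c\,d^{-M_r}\,C_{M_k}\cdots C_{M_{r+1}}\le\varepsilon/k .
\]
These choices do not depend on $S$, $n$ or $D$. For $r>p$, the integral $\int-u_{r-1}^D\omega^{r-p}\wedge S_r$ contains a factor $\omega$. By the definition of $b(S)$ and Lemma~\ref{lem:flag}, it is at most $b(S)$ plus a constant. Finally, $S_p=\nu$ and $I_n(\nu,D)=\int I_n(\delta_y,D)\,d\nu(y)$. Stopping before the step $r=p$ gives the first bound, and performing that step gives the second.
\end{proof}

\section{Maximally attracting subvarieties}\label{s:attr}

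\subsection{Multiplicities}
We have $o_n\ge1$ and $o_{n+m}(Y)\ge o_n(Y)\,o_m(f^n(Y))$. So the condition defining $\A$ can be checked along the multiples of any period, and $f$ permutes the members of $\A$.

Suppose that $f^n(Y)=Y$. Let $m_n(Y)$ be the smallest multiplicity along $Y$ of a divisor $(f^n)_*(\mathrm{div}\,h)$, where $h\ne0$ is a homogeneous polynomial vanishing on $Y$.

\begin{lemma}\label{lem:mult}
Let $Y$ be irreducible of codimension $s$, with $f^n(Y)=Y$. Put $o:=d^{-n}o_n(Y)$ and $m:=d^{-(k-1)n}m_n(Y)$. Then $m\ge o^{s-1}$. If $s\ge2$, we also have $o\ge m^{s-1}$.
\end{lemma}

\begin{proof}
Let $(\mathcal O,\mathfrak m)$ be the local ring of $X$ at the generic point of $Y$, and let $\mathfrak a$ be the ideal generated by $(f^n)^*\mathfrak m$. The restriction of $f^n$ to $Y$ has degree $d^{(k-s)n}$. By the projection formula \cite[Example~4.3.6]{Fulton}, the multiplicity of $(f^n)_*(\mathrm{div}\,h)$ along $Y$ is at least $d^{(k-s)n}e(\mathfrak a;\mathcal O/h)$, where $e$ is the Hilbert--Samuel multiplicity. Equality holds if $h$ vanishes on no other component of $f^{-n}(Y)$. Since $\mathfrak a\subset\mathfrak m^{o_n(Y)}$, we get $e(\mathfrak a;\mathcal O/h)\ge o_n(Y)^{s-1}$. This is the first inequality.

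Let $e_i$ be the mixed multiplicity of $i$ copies of $\mathfrak a$ and $s-i$ copies of $\mathfrak m$. Then $e_1=o_n(Y)$, and $e_{s-1}=e(\mathfrak a;\mathcal O/h)$ for a general $h$. So $e_{s-1}\ge m\,d^{(s-1)n}$. The number $e_s$ is the local degree of $f^n$ at a general point of $Y$, so $e_s\le d^{sn}$. The inequalities of Teissier and Rees--Sharp state that $e_i^2\le e_{i-1}e_{i+1}$, see \cite[Chapter~17]{HS}. They give $e_{s-1}^{s-1}\le e_1e_s^{s-2}$, which yields the second inequality.
\end{proof}

\begin{lemma}\label{lem:finite}
If $E\in\A$ has period $l$, then $f^{-l}(E)=E$. The family $\A$ is finite, and its members lie in $\E$.
\end{lemma}

\begin{proof}
Let $s:=\codim E$, and let $e$ be the local degree of $f^l$ at a general point of $E$. For all $i$ we have $e^i\ge o_{il}(E)^s\ge c\,d^{sil}$, with $c>0$ fixed. So $e\ge d^{sl}$, and a general point of $E$ has all its $d^{kl}$ preimages in $E$. Since $f$ is open, $f^{-l}(E)=E$. The same holds for each $f^i(E)$, so their union is totally invariant. We conclude by Theorem~\ref{thm:DS}.
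\end{proof}

\begin{lemma}\label{lem:attr}
Let $E\in\A$ have period $l$. There are positive constants $c$, $C$ and $C_n$ such that
\begin{enumerate}
\item[(1)] $d^{-n}u_{f^n(E)}\circ f^n\le c\,u_E+C$ for all $n$;
\item[(2)] $d^{-(k-1)n}(f^n)_*u_E\le c\,u_E+C_n$ for all multiples $n$ of $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
A negative $\omega$-psh function with Lelong number at least $c'$ at every point of $E$ is bounded above by $c'\log\dist(\cdot,E)+O(1)$, uniformly. By \eqref{eq:loj}, it is enough to bound Lelong numbers from below.

The function $g_n+d^{-n}u_{f^n(E)}\circ f^n$ is negative and $\omega$-psh. Its Lelong numbers on $E$ are at least a fixed multiple of $d^{-n}o_n(E)$. This gives (1). The left-hand side of (2) differs by a bounded function from a quasi-potential of $d^{-(k-1)n}(f^n)_*\omega_{u_E}$. By Crofton's formula, $t\,\omega_{u_E}$ is an average of divisors containing $E$. So (2) follows from the first inequality of Lemma~\ref{lem:mult}.
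\end{proof}

\subsection{Currents with and without excess}
Let $\Sigma_p$ be the union of the members of $\A$ of dimension at most $p-1$. In this subsection $S$ is a positive closed $(p,p)$-current of mass $1$, with $1\le p\le k$, and $q:=k-p$.

\begin{proposition}\label{prop:vanish}
If $S$ satisfies \emph{(ii)}, then $L^nS\to0$ on a neighbourhood of $\Sigma_p$.
\end{proposition}

\begin{proof}
Take $E\in\A$ with $\dim E\le p-1$, so that $j=q$ in \eqref{eq:defex}. Put $u:=u_{f^n(E)}$ and $w:=d^{-n}u^{2d^n}\circ f^n$. The function $w$ is $\omega_n$-psh with values in $[-2,0]$. By Lemma~\ref{lem:attr}(1), $w\le-1$ on a neighbourhood of $E$ which does not depend on $n$. By \eqref{eq:exenergy},
\[
\int-w\,(\omega_n+dd^cw)^q\wedge L^nS=d^{-n}\int-u^{2d^n}\,\omega^q_{u^{2d^n}}\wedge S\longrightarrow0 .
\]
Lemma~\ref{lem:CS}, with $\beta=\omega_n$ and $w_i=-g_n-\|g_n\|_\infty$, then gives $\int-w\,\omega^q\wedge L^nS\to0$.
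\end{proof}

\begin{proposition}\label{prop:nec}
If $S$ fails \emph{(i)} or \emph{(ii)}, then $T^p$ is not a limit value of the means $N^{-1}\sum_{n<N}L^nS$.
\end{proposition}

\begin{proof}
Suppose that it is. By \eqref{eq:wedge}, $T^{p+i}$ is then a limit value of the means associated with $S\wedge\omega^i$. The measures $L^n(S\wedge\omega^q)$ all give the same mass to the closed set $\E$, and $\mu(\E)=0$. So (i) holds.

Assume now that $\ex(S,E)>0$ for some $E\in\A$ of period $l$. Replacing $S$ by $S\wedge\omega^{q-j}$, we may assume that $j=q$, that is, $\codim E\ge q+1$. Put $u:=u_E$ and fix a multiple $n$ of $l$. The positive constants $c_i$ below do not depend on $n$.

Consider a point $x'\notin E$ such that $s:=-d^{-n}u(x')$ is large in terms of $n$. By Lemma~\ref{lem:attr}, the values of $-u$ at the $d^{kn}$ preimages of $x'$ are at most $2s/c$, and their mean is at least $cs/2$. So a proportion at least $c_1$ of these values exceed $cs/4$. If $x'\in E$, all its preimages lie in $E$. For large $D$, we deduce that
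\[
d^{-kn}(f^n)_*(-u^D)\ge c_2D\quad\text{on }\{u\le1-Dd^n\}.
\]
The measure $\omega^q_{u^{Dd^n}}\wedge S$ gives mass at least $\ex(S,E)$ to this set. Its image under $L^n$ is $\omega_w^q\wedge L^nS$, where $w:=g_n+d^{-n}u^{Dd^n}\circ f^n$ takes values in $[-2D,0]$. Hence $\int-u^D\omega_w^q\wedge L^nS\ge c_3D$. Apply Lemma~\ref{lem:CS} and let $D\to\infty$. By \eqref{eq:exenergy}, we get $\ex(L^nS,E)\ge c_4$.

We now average the inequality in \eqref{eq:exenergy} over $n$ and pass to the limit. This gives
\[
\int-u^D\,\omega_{u^D}^q\wedge T^p\ge c_4(D-1)/l\qquad\text{for all }D\ge2 .
\]
By Lemmas~\ref{lem:stokes} and~\ref{lem:flag}, the left-hand side is bounded. This is a contradiction.
\end{proof}

\section{Decay of the energy outside $\Sigma_p$}\label{s:decay}

We again assume that $1\le p\le k-1$ and put $q:=k-p$. This section proves the following estimate.

\begin{proposition}\label{prop:decay}
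Let $K$ be a compact set disjoint from $\Sigma_p$. Then
\[
\lim_{n\to\infty}\ \sup_{y\in K}\ \sup_{D\ge2}\ d^{-n}I_n(\delta_y,D)=0 .
\]
\end{proposition}

\subsection{Preimages of small balls}
Let $N$ run through an infinite set of integers, and take $y_N\to y$ and $D_N\to\infty$. Put
\[
w_N:=\varphi^{D_N}(\cdot,y_N),\qquad\mu_{N,m}:=L^m(\omega_{w_N}^k),\qquad\tau_m:=d^{-m}D_N .
\]
The probability measure $\mu_{N,0}$ is supported in a ball around $y_N$ whose radius tends to $0$. The measure $\mu_{N,m}$ is the Monge--Amp\`ere measure of $g_m+d^{-m}w_N\circ f^m$. So Lemma~\ref{lem:stokes} gives
\begin{equation}\label{eq:vmu}
\int-v\,d\mu_{N,m}\lesssim1+\tau_m .
\end{equation}

\begin{lemma}\label{lem:balls}
Assume that $y\notin\Sigma_p$. For every algebraic set $Z$ with $\dim Z\le p-1$ and every $\eta>0$, there is an integer $m$ such that $\liminf_N\mu_{N,m}\{u_Z<-\eta\tau_m\}<\eta$.
\end{lemma}

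\begin{proof}
For a family of Borel sets $B=(B_{N,m})$, define $\mathbf P(B)$ as follows. Take the limit of $\mu_{N,m}(B_{N,m})$ in $N$ along a fixed free ultrafilter, and then a fixed Banach limit in $m$. This defines a finitely additive probability. Since $f_*\mu_{N,m}=\mu_{N,m-1}$, it is invariant under the shift $B\mapsto(f^{-1}B_{N,m-1})$.

For an algebraic set $Y$ and $c>0$, let $Y[c]$ be the family of the sets $\{\dist(\cdot,Y)<e^{-c\tau_m}\}$. Call $Y$ \emph{null} if $\mathbf P(Y[c])=0$ for all $c>0$. By \eqref{eq:loj}, it is enough to show that $Z$ is null. Suppose not, and let $Y\subset Z$ be a minimal algebraic subset which is not null. Finite unions of null sets are null, so $Y$ is irreducible. Fix $c$ with $\kappa:=\mathbf P(Y[c])>0$.

\smallskip
\noindent\textbf{Step 1. The set $Y$ is periodic.}
All the shifts of $Y[c]$ have probability $\kappa$. So $Y[c]$ meets its $l$-th shift with positive probability, for some $l\ge1$. By \L ojasiewicz's inequality, $\dist(x,Y)+\dist(f^l(x),Y)$ dominates a power of $\dist(x,Y\cap f^{-l}(Y))$. Hence $Y\cap f^{-l}(Y)$ is not null. By minimality, $f^l(Y)=Y$.

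\smallskip
\noindent\textbf{Step 2. A point with many good preimages near $Y$.}
Let $n$ be a multiple of $l$. Let $h$ be a polynomial realizing $e:=m_n(Y)$, and let $P$ be an equation of $(f^n)_*(\mathrm{div}\,h)$. We write $\|P\|:=|P(z)|/|z|^{\deg P}$. Then
\begin{equation}\label{eq:norm}
\log\|P\|=(f^n)_*\log\|h\|+O(1).
\end{equation}
Here and in Step~3, the terms $O(1)$ may depend on everything except $N$. Let $Q$ be the maximum of the $\|\partial^\alpha P\|$ over $|\alpha|=e$. The set $Y':=Y\cap\{Q=0\}$ is a proper algebraic subset of $Y$, so it is null. By \L ojasiewicz's inequality, there is $a\ge1$ such that
\begin{equation}\label{eq:Q}
\dist(\cdot,Y)+Q\ge a^{-1}\dist(\cdot,Y')^a .
\end{equation}

Fix $0<\varepsilon<cd^{-n}/a$. For $m\geq n$, write $\tau:=\tau_{m-n}=d^n\tau_m$. By \eqref{eq:vmu}, we have $\int-J_n\,d\mu_{N,m}\lesssim n+\tau$. So there is a constant $B$, \emph{independent of $n$}, such that the family $\{J_n<-B\tau\}$ has probability at most $\kappa/2$. Call a point $x$ \emph{good} if
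\[
\dist(x,Y)<e^{-c\tau_m},\qquad J_n(x)\ge-B\tau,\qquad\dist(f^n(x),Y')\ge e^{-\varepsilon\tau}.
\]
The good points have probability at least $\kappa/2$. Thus, for some $m$ and infinitely many $N$, they have $\mu_{N,m}$-measure at least $\kappa/4$. Since $\mu_{N,m}=L^n\mu_{N,m-n}$, for each such $N$ there is a point $x'$ with at least $\kappa d^{kn}/4$ good preimages under $f^n$. These preimages are not critical, so they are distinct.

\smallskip
\noindent\textbf{Step 3. The set $Y$ is maximally attracting.}
Put $B':=2B+c+1$, and let $\mathbb B$ be the ball of center $x'$ and radius $e^{-B'\tau}$. At a good preimage $x$ of $x'$ we have $s_k(Df^n)\ge e^{-B\tau}$. For large $N$, the inverse function theorem gives an inverse branch of $f^n$ on $\mathbb B$ which sends $x'$ to $x$, and whose image lies within distance $e^{-c\tau}$ of $x$. Distinct branches take distinct values at every point. Since $\|h\|=O(\dist(\cdot,Y))$, the identity \eqref{eq:norm} gives
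\[
\sup_{\mathbb B}\log\|P\|\le-\frac{\kappa}{4}\,d^{kn}\,c\,\tau_m+O(1)=-\frac{\kappa c}4\,d^{(k-1)n}\tau+O(1).
\]
On the other hand, $\log\dist(x',Y)\le-cd^{-n}\tau+O(1)$. By \eqref{eq:Q} and the choice of $\varepsilon$, we get $\log Q(x')\ge-a\varepsilon\tau+O(1)$. Cauchy's inequalities then give
\[
\sup_{\mathbb B}\log\|P\|\ge-(eB'+a\varepsilon)\tau+O(1).
\]
Let $N\to\infty$, and then $\varepsilon\to0$. We obtain $m_n(Y)\ge\frac{\kappa c}{4B'}\,d^{(k-1)n}$ for every multiple $n$ of $l$. As $\codim Y\ge k-p+1\ge2$, Lemma~\ref{lem:mult} shows that $Y\in\A$.

\smallskip
\noindent\textbf{Step 4. Conclusion.}
Since $\kappa>0$, for some $m$ the supports of the $\mu_{N,m}$ accumulate on $Y$. Their images under $f^m$ converge to $y$. So $y\in f^m(Y)\subset\Sigma_p$, which is a contradiction.
\end{proof}

\subsection{The truncated energy}

\begin{lemma}\label{lem:trunc}
Let $K$ be as in Proposition~\ref{prop:decay}, and let $0<\varepsilon\le1$. Then $d^{-N}I_N(\delta_y,\varepsilon d^N)\to0$ uniformly for $y\in K$.
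\end{lemma}

\begin{proof}
Suppose that $d^{-N}I_N(\delta_{y_N},\varepsilon d^N)\ge\kappa>0$ along a subsequence, with $y_N\to y\in K$. We make three choices, in this order.
\begin{itemize}
\item Fix a large number $A\ge1$. Let $Z_{p-1},\dots,Z_{k-1}$ be given by Proposition~\ref{prop:descent} with $1/A$ in place of $\varepsilon$. We write $C_A$ for constants which depend only on $f$, $A$ and these sets.
\item Fix $\eta>0$, small in terms of $A$.
\item Apply Lemma~\ref{lem:balls} to $Z_{p-1}$, with $D_N:=\varepsilon d^N$. This gives an integer $m$ and a subsequence along which
\begin{equation}\label{eq:small}
\mu_{N,m}\{u_{p-1}<-\eta\tau_m\}<\eta .
\end{equation}
\end{itemize}
Put $n:=N-m$, so that $\tau_m=\varepsilon d^n\le d^n$. Define
\[
W:=d^{-m}w_N\circ f^m,\quad V:=\sum_{i=0}^{p-1}\omega_{w_N}^i\wedge\omega^{p-1-i},\quad U:=-W\,L^mV,\quad S:=L^m(\omega_{w_N}^p).
\]
Then $0\le U\le d^nL^mV$ and $dd^cU=\omega_m^p-S$. Let $R_n:=d^{-(p-1)n}(f^n)_*\omega^{q+1}$, a positive closed current of mass $1$. Since $(\omega+\omega_{w_N})^{p-1}\lesssim V$, our assumption gives
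\begin{equation}\label{eq:start}
\kappa\lesssim d^{-n}\langle R_n,U\rangle .
\end{equation}

By Lemma~\ref{lem:point}, $\|U\|_{L^1}\lesssim1$. We also have $b(S)\lesssim1$. To see this, write
\[
\omega\wedge(S-\omega^p)=(\omega-\omega_m)\wedge S+(\omega_m^{p+1}-\omega^{p+1})-dd^cU\wedge\omega_m .
\]
The first two terms contribute $\lesssim1$ to $b(S)$, by Lemma~\ref{lem:stokes}. The third contributes at most $\int U\wedge\omega_m\wedge\omega_{w_0}\wedge\dots\wedge\omega_{w_{q-1}}$, which is $\lesssim1$ by Lemma~\ref{lem:point}.

\smallskip
\noindent\textbf{Step 1. Localization and regularization.}
Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-2]$. Put $\chi:=\chi_0(J_n/(Ad^n))$, and consider the non-closed current
\[
R':=d^{-(p-1)n}(f^n)_*(\chi\,\omega^{q+1})\le R_n .
\]
We have $1-\chi\le-J_n/(Ad^n)$, and $\|V\|_{L^{1+1/k}}\lesssim1$ by \eqref{eq:theta}. So Lemma~\ref{lem:jac} gives
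\[
\langle R_n-R',U\rangle\le\frac1A\int-J_n\,L^NV\wedge\omega^{q+1}\lesssim\frac{d^n}A .
\]

On the support of $\chi$ we have $\|(Df^n)^{-1}\|\le e^{2Ad^n}$. There we also have $\|dJ_n\|\le e^{O(n)+2Ad^n}$, because $\|dv\|\lesssim e^{-v}$. Moreover $\|f^n\|_{\mathcal C^2}\le e^{O(n)}$. Hence $R'$ is a smooth form with $\|R'\|_{\mathcal C^1}\le e^{c_1Ad^n}$, where $c_1\ge1$ depends only on $f$. Put $\rho:=e^{-c_1Ad^n}$. Then
\[
|\langle R',U-U_\rho\rangle|\lesssim\rho\,\|R'\|_{\mathcal C^1}\|U\|_{L^1}\lesssim1 .
\]
Since $U_\rho\ge0$, we conclude that
\begin{equation}\label{eq:step1}
\langle R_n,U\rangle\lesssim\langle R_n,U_\rho\rangle+d^n/A+1 .
\end{equation}

\smallskip
\noindent\textbf{Step 2. Use of the recursion.}
Put $D:=(c_0c_1+2)Ad^n$, so that $S_\rho\le e^D\omega^p$. Fix a smooth form $U'$, depending only on $m$, with $dd^cU'=\omega_m^p-\omega^p$. Both $U'_\rho-U_\rho$ and the form $U_{S_\rho}$ of Lemma~\ref{lem:kernel} are potentials of $S_\rho-\omega^p$. They have the same pairing with the $dd^c$-exact current $R_n-\omega^{q+1}$. Hence
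\[
\langle R_n,U_\rho\rangle\lesssim I_n(S_\rho,D)+\|U'\|_\infty .
\]
By Proposition~\ref{prop:descent},
\begin{equation}\label{eq:step2}
d^{-n}\langle R_n,U_\rho\rangle\lesssim\frac1A+\frac{C_A}D\int-u_{p-1}^D\,\omega_{u_p^D}\wedge\dots\wedge\omega_{u_{k-1}^D}\wedge S_\rho+o(1).
\end{equation}

\smallskip
\noindent\textbf{Step 3. The remaining integral.}
The integral in \eqref{eq:step2} is an average, over unitary maps $\gamma$ within distance $\rho$ of the identity, of
\[
I_\gamma:=\int-u\,\Gamma\wedge S,\qquad\text{where}\quad u:=u_{p-1}^D\circ\gamma,\quad\Gamma:=\bigwedge_{i=p}^{k-1}\omega_{u_i^D\circ\gamma}.
\]
Put $w:=g_m+W$. This function is $\omega$-psh with values in $[-D,0]$, and we have $S=\omega_w^p$ and $\mu_{N,m}=\omega_w^k$. Stokes' formula and Lemma~\ref{lem:flag} give
\begin{equation}\label{eq:Igamma}
I_\gamma\le C_A+\sum_{i=0}^{p-1}\int-w\,\Gamma\wedge\omega_w^i\wedge\omega^{p-1-i}\wedge\omega_u .
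\end{equation}
Stokes' formula and Lemma~\ref{lem:point} also give
\[
\int-w\,\omega_w^{k-1}\wedge\omega_u\le\int-w\,\omega_w^{k-1}\wedge\omega+\int-u\,\omega_w^k\lesssim1+\int-u\,d\mu_{N,m}.
\]

On the set $\{u_{p-1}\ge-\eta\tau_m\}$, the distance to $Z_{p-1}$ is much larger than $\rho$, by \eqref{eq:loj} and because $\eta$ is small. So $-u\le C_A(1+\eta d^n)$ on this set. Elsewhere $-u\le D$. By \eqref{eq:small}, we get $\int-u\,d\mu_{N,m}\le C_A(1+\eta D)$. We now apply Lemma~\ref{lem:CS} with $\Theta=\omega_u$ to each term of \eqref{eq:Igamma}. This gives $I_\gamma/D\le C_A\eta^{2^{1-k}}+o(1)$, uniformly in $\gamma$.

\smallskip
Combining this bound with \eqref{eq:start}, \eqref{eq:step1} and \eqref{eq:step2}, we find $\kappa\lesssim1/A+C_A\eta^{2^{1-k}}$. This is false when $A$ is large and $\eta$ is small in terms of $A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}}
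Take $y\in K$ and $D\ge2$, and put
\[
W:=d^{-n}\varphi^D(f^n(\cdot),y),\qquad\alpha:=2\omega_n+dd^cW\ge0,\qquad\Gamma:=\alpha^{p-1}\wedge\omega^q .
\]
Then $d^{-n}I_n(\delta_y,D)=\int-W\,\omega\wedge\Gamma$. We first show that the very negative values of $W$ contribute little. Since $q\ge1$, Lemma~\ref{lem:point} gives
\[
\int dW\wedge d^cW\wedge\Gamma\le\int-W\,\omega\wedge\alpha^p\wedge\omega^{q-1}\lesssim1 .
\]
As $dg_n\wedge d^cg_n\lesssim\omega+dd^ce^{g_n}$, the same lemma gives $\int-W\,dg_n\wedge d^cg_n\wedge\Gamma\lesssim1$. For $t\ge1$, put $h:=(-W-t)^+$. We write $\omega=\omega_n-dd^cg_n$ and use Lemma~\ref{lem:point} and the Cauchy--Schwarz inequality:
\begin{align*}
\int h\,\omega\wedge\Gamma&=\int h\,\omega_n\wedge\Gamma+\int dh\wedge d^cg_n\wedge\Gamma\\
&\lesssim d^{-n}+\Big(\int_{\{W<-t\}}dg_n\wedge d^cg_n\wedge\Gamma\Big)^{1/2}\lesssim d^{-n}+t^{-1/2}.
\end{align*}

Now fix $0<\varepsilon\le1$ and put $D':=\varepsilon d^n$, with $n$ large. The set $\{W<-\varepsilon\}$ is empty if $D\le D'$. Otherwise it is contained in $B:=\{\varphi(f^n(\cdot),y)\le1-D'\}$. The measures $\omega\wedge\Gamma$ built with $D$ and with $D'$ agree outside $B$ and have the same total mass. So they give the same mass to $B$, and this mass is at most $I_n(\delta_y,D')/(D'-1)$. Since $-W\le\varepsilon+t\,\mathbf 1_{\{W<-\varepsilon\}}+h$, we obtain
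\[
d^{-n}I_n(\delta_y,D)\lesssim\varepsilon+\frac t\varepsilon\,d^{-n}I_n(\delta_y,\varepsilon d^n)+d^{-n}+t^{-1/2}.
\]
Let $n\to\infty$ and use Lemma~\ref{lem:trunc}. Then let $\varepsilon\to0$ and $t\to\infty$. \qed

\section{Proofs of the main results}\label{s:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The conditions are necessary by Proposition~\ref{prop:nec}. We prove that they are sufficient by descending induction on $p$. For $p=k$, this follows from Theorem~\ref{thm:DS} and dominated convergence.

Let $p<k$ and assume that $S$ satisfies (i) and (ii). Then $S\wedge\omega$ satisfies (i). It also satisfies (ii). Indeed, for $\Gamma$ positive and closed of bidimension $(1,1)$ we have $\int-u^D\omega\wedge\Gamma\le\int-u^D\omega_{u^D}\wedge\Gamma$, so \eqref{eq:exenergy} gives $\ex(S\wedge\omega,E)\le\ex(S,E)$. By induction, $L^n(S\wedge\omega)\to T^{p+1}$.

Let $\mathscr L$ be the set of limit values of $(L^nS)$. By \eqref{eq:wedge}, every $S'\in\mathscr L$ satisfies $S'\wedge T=T^{p+1}$. Therefore
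\[
\omega\wedge(S'-\omega^p)=(\omega-T)\wedge S'+(T^{p+1}-\omega^{p+1}),
\]
and Lemma~\ref{lem:stokes} gives $b(S')\lesssim1$. By Proposition~\ref{prop:vanish}, there is a compact set $K$, disjoint from $\Sigma_p$, which supports $S'_\rho$ for all $S'\in\mathscr L$ and all small $\rho$.

Fix $S_\infty\in\mathscr L$, a smooth real $(q,q)$-form $\Phi$ with $\|dd^c\Phi\|_\infty\le1$, and $\varepsilon>0$. By compactness and the continuity of $L$, for each $n$ we can write $S_\infty=L^nS'$ with $S'\in\mathscr L$. We apply Lemma~\ref{lem:kernel} and Proposition~\ref{prop:descent} to $S'_\rho$, with $\Psi=dd^c\Phi$ and $D$ large. The probability measure $\nu$ in that proposition is supported in $K$. So, for large $n$,
\[
|\langle L^nS'_\rho-\omega_n^p,\Phi\rangle|\lesssim\varepsilon+C_\varepsilon\,d^{-n}\Big(n+\sup_{y\in K}\sup_{D\ge2}I_n(\delta_y,D)\Big).
\]
Letting $\rho\to0$, we get the same bound for $|\langle S_\infty-\omega_n^p,\Phi\rangle|$. By Proposition~\ref{prop:decay}, letting $n\to\infty$ gives $|\langle S_\infty-T^p,\Phi\rangle|\lesssim\varepsilon$. Hence $S_\infty=T^p$. \qed

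\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
It is enough to show that $\ex([H],E)=0$ if and only if $H$ meets $E$ properly. We use the notation of \eqref{eq:defex}. Intersect $H$ with $q-j$ general hyperplanes and with $j$ general members of the linear system spanned by the $h_a$. By Crofton's formula, the number of points of this intersection outside $E$ is $t^j(\deg H-\ex([H],E))$.

If $H$ meets $E$ properly, then $\dim(H\cap E)<q-j$ and the intersection avoids $E$. By the theorems of Bertini and B\'ezout, it consists of $t^j\deg H$ points. Otherwise the intersection meets $E$. It has at most $t^j\deg H$ irreducible components \cite[Example~12.3.1]{Fulton}, so it has fewer than $t^j\deg H$ points outside $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
Clearly (a) implies (b). A positive closed $(p,p)$-current has no mass on algebraic sets of dimension less than $k-p$, so (c) implies (a) by Theorem~\ref{thm:main}. Suppose that (c) fails. Then there is a subvariety $H$ of codimension $p$ which lies in $\E$ or contains a member of $\A$. The current $S:=[H]/\deg H$ fails (i) or (ii). Any limit value of $N^{-1}\sum_{n<N}L^nS$ is fixed by $L$, and it differs from $T^p$ by Proposition~\ref{prop:nec}. So (b) fails.
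\end{proof}

\section{An example}\label{s:examples}

A totally invariant subvariety need not be maximally attracting. In that case, a current may have excess along it and still satisfy \eqref{eq:conv}. The following map is modelled on examples in dimension two from \cite{FS,FJ}.

\begin{proposition}
Let $f[x:y:z:t]:=[2xt^{d-1}+y^d:z^d:x^d:t^d]$ on $\P^3$, and let $a:=[0:0:0:1]$. Then $f^{-1}(a)=\{a\}$, and $d^{-2n}(f^n)^*[H]\to T^2$ for a general line $H$ through $a$.
\end{proposition}

\begin{proof}
The first assertion is immediate. A general line through $a$ is not contained in $\E$, and it avoids any given point or curve which does not contain $a$. By Corollary~\ref{cor:var}, it is enough to show that $a\notin\Sigma_2$.

The eigenvalues of $Df(a)$ are $2,0,0$. So $a$ has a smooth local unstable curve $W^u$, and $f$ is invertible on the germ $(W^u,a)$. Suppose that $a\in E$, where $E\in\A$ has dimension at most $1$ and period $l$. Every point of $W^u$ can be written as $f^{il}(x_i)$ with $x_i\to a$. Lemma~\ref{lem:attr}(1) then shows that $W^u\subset E$, so $E$ is a curve. The map $f^l$ induces a map of degree $d^l$ on the normalization of $E$. The finite set of points over $a$ is totally invariant for this map, so all these points are critical. This is impossible for the point corresponding to $W^u$.
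\end{proof}

\section{Final remarks and further questions}\label{s:final}

\subsection{Speed of convergence}
Our proof gives no rate, because Lemma~\ref{lem:balls} is qualitative. For a general current, a rate would have to take into account how fast the quantities $D^{-1}\int-u_E^D\,S\wedge\omega^{q-j}\wedge\omega_{u_E^D}^j$ tend to zero for $E\in\A$, and how much mass $S$ has near $\E$. It would be interesting to bound the distance from $L^nS$ to $T^p$ in terms of these data.

\subsection{Currents that fail the criterion}
Theorem~\ref{thm:main} does not describe the limit values of $L^nS$ when (i) or (ii) fails. They can form a large set. For instance, for the map $(z,w)\mapsto(z^d,w^d)$, all the currents $dd^c\max(\log|z|,s\log|w|)$ with $0<s\le1$ are totally invariant. Is there an integer $l$, depending only on $f$, such that $L^{nl}S$ converges for every positive closed current $S$?

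\end{document}
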